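\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{{\rm poly}}
\newcommand{\polylog}{{\rm polylog}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\gap}{{\rm gap}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Deterministic Near Neighbor Search for High Dimensional Norms\\ via Bounded Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
With randomization, near neighbor search in high dimensions admits approximation $1+\eps$ with polynomial space and fast queries. For deterministic data structures with polynomial preprocessing time, the best known approximation has remained $3+\eps$ since the work of Indyk (SODA 2000).

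We close this gap. For $n$ points in $\ell_2^d$ or $\ell_1^d$, we give a deterministic $(1+\eps)$-approximate data structure with space $n^{\tilde O(1/\eps^2)}\cdot\poly(d)$ and query time $\poly(d,\log n,1/\eps)$. For every approximation $c>1$, we also match the entire time--space tradeoff of the best known randomized data structures, up to $\poly(d)$ factors and an arbitrarily small constant in the exponents. For example, in Euclidean space we obtain space $O(dn^{1+\rho})$ and query time $O(d^2n^{\rho})$ for any $\rho>1/(2c^2-1)$. For fixed parameters, the preprocessing time is polynomial.

Both results follow from a deterministic black-box reduction to dimension $O(\log n)$ that loses only a factor $1+\eps$ in the approximation. The reduction needs sketches that preserve the geometry of the data points only. If they mislead the query algorithm, their wrong answers show how to move the query closer to its near neighbor.
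\end{abstract}

\section{Introduction}

\subsection{Near Neighbor Search}

Let $P$ be a set of $n$ points in a $d$-dimensional normed space. A \emph{$c$-approximate near neighbor} ($c$-ANN) structure for $P$ with radius $r$ receives a query $q$. If some point of $P$ is within distance $r$ of $q$, it must return a point of $P$ within distance $cr$ of $q$. We scale so that $r=1$ unless stated otherwise. The \emph{nearest} neighbor problem reduces to this one with polylogarithmic overhead \cite{HIM12}. See \cite{AIR18} for a survey of the problem and its applications.

The randomized bounds are well established. In $\ell_1$ and $\ell_2$, approximation $1+\eps$ is possible with space $n^{\tilde O(1/\eps^2)}\poly(d)$ and query time $\poly(d,\log n,1/\eps)$ \cite{IM98,KOR00}. Locality sensitive hashing (LSH) gives smaller space at the price of slower queries. The line of work \cite{IM98,AI06,AR15} led to the Euclidean structure of \cite{ALRW17}. Up to the dependence on $d$, it has space $n^{1+\rho_u+o(1)}$ and query time $n^{\rho_q+o(1)}$ whenever $\rho_u,\rho_q\ge0$ satisfy
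\begin{equation}\label{eq:tradeoff}
c^2\sqrt{\rho_q}+(c^2-1)\sqrt{\rho_u}~\ge~\sqrt{2c^2-1}~.
\end{equation}
The same paper shows that \eqref{eq:tradeoff} is optimal in a model that captures hashing based structures.

Randomness has been removed from these results only in part. The structures of \cite{Kle97,KOR00} are, with high probability, correct on all queries at once, but no efficient way to certify this event is known. The Las Vegas structures of \cite{Ind00,Pag16,Ahl17,Wei19} never err, but their query time is bounded only in expectation. Deterministic $(1+\eps)$-approximations are known for the offline problem, where all the queries are given in advance \cite{ACW20}.

We call a structure \emph{deterministic} if neither preprocessing nor queries use random bits, and all its bounds hold in the worst case. Indyk \cite{Ind00} gave such a structure for Hamming space with approximation $3+\eps$, polynomial preprocessing time and query time $\poly(d\log n)$. To the best of our knowledge, the factor $3$ has not been improved. For space $n^{1+\eta}\poly(d)$ and query time $\poly(d\log n)$, Krauthgamer, Petruschka and Petruschka \cite{KPP26} recently obtained approximation $O(\eta^{-2}\log\log n)$ in $\ell_1$ and $\ell_2$.

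\subsection{Bounded Decompositions}

Our starting point is the spanner construction of Filtser and Neiman \cite{FN18}. They convert an LSH family into partitions whose clusters \emph{always} have small diameter, and they represent each cluster by a single center. A close pair may be clustered with only a small probability $\delta$, but about $\delta^{-1}\log n$ partitions cover all close pairs. To control the cost, they cover only the pairs of a net.

This scheme suits derandomization. The usual LSH analysis must separate a query from its far points, and there are exponentially many essentially different queries. In contrast, a diameter bound involves only pairs of \emph{data} points, so it can be checked and enforced in polynomial time. It remains to cluster every query with its near neighbor. For this we use linear sketches that preserve every squared distance exactly \emph{on average}, so that one of them does not expand the relevant pair. Averaging arguments of this kind appear in \cite{Ind00,Ahl17,Wei19}. Once the dimension is $O(\log n)$, the queries have a net of polynomial size, and the covering argument of \cite{FN18} can be applied to that net deterministically.

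On its own, this approach stops at approximation $3$. The data points that appear to be within distance $1$ of the query may form a cluster of diameter $2$, and its center may then be at distance $3$ from the query. Our main new step is to learn from such a bad center.

\subsection{Our Results}

We show that $c(1+\eps)$-ANN in Euclidean space reduces deterministically to $\poly(d)$ calls to $c$-ANN structures in dimension $O(\log n)$. Here the constants depend on $c$, $\eps$ and the diameter of $P$, and a preliminary decomposition makes the diameter constant. The reduction (Theorem~\ref{thm:reduction}) treats the low dimensional structures as black boxes. We then construct these structures deterministically. Table~\ref{tab:results} lists the outcome, and Corollary~\ref{cor:l1} extends it to $\ell_1$ and Hamming space.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Approximation} & \textbf{Space} & \textbf{Query time} & \\ \hline
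$3+\eps$ (Hamming) & $n^{O_\eps(1)}$ & $\polylog(n)$ & \cite{Ind00}\\ \hline
$O(\eta^{-2}\log\log n)$ & $\tilde O(n^{1+\eta})$ & $\polylog(n)$ & \cite{KPP26}\\ \hline\hline
$1+\eps$ & $n^{O(\eps^{-2}\log(1/\eps))}$ & $\polylog(n)$ & Corollary~\ref{cor:eps}\\ \hline
any $c>1$ & $n^{1+\rho_u+\eta}$ & $n^{\rho_q+\eta}$ & Corollary~\ref{cor:tradeoff}\\ \hline
$O(\eta^{-3/2})$ & $n^{1+\eta}$ & $\polylog(n)$ & Theorem~\ref{thm:const}\\ \hline
\end{tabular}
\caption{Deterministic structures with polynomial preprocessing time, for Euclidean space unless noted. Factors of $\poly(d)$ are omitted, $\eps,\eta>0$ are arbitrary constants, and $\rho_u,\rho_q$ satisfy \eqref{eq:tradeoff}.}\label{tab:results}
\end{table}

The closest relative of our reduction is the work on terminal embeddings \cite{NN19}. In particular, Cherapanamjeri and Nelson \cite{CN21} compute a low dimensional image of a query by repeatedly finding violated constraints with randomized near neighbor structures. The tree in Section~\ref{sec:tree} follows \cite{AR15,ALRW17} and uses spherical filters as in \cite{BDGL16}. What is new there is the deterministic choice of filters that serve all queries.

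We match the randomized bounds in space and query time, but not in preprocessing time. The exponent of the latter is large, and depends on the parameters.

\section{Preliminaries}

We write $\|\cdot\|$ for the Euclidean norm and $B(x,r)$ for a closed ball. Point sets may contain repetitions. We work in the real RAM with the floor function and the elementary functions. Dictionaries are balanced search trees. After padding with zeros, $d$ is a power of two. A set with fewer than $d$ points, or with $O(1)$ points, can be scanned in time $O(d^2)$. So whenever we build a structure for $n$ points, we assume that $n\ge d$ and that $n$ is sufficiently large.

\paragraph{Nets.}
The \emph{$\gamma$-grid} in $\R^m$ is $(\gamma/\sqrt m)\mathbb{Z}^m$. Rounding a point to it takes $O(m)$ time and moves the point by at most $\gamma$. A unit ball has volume at most $(2\pi e/m)^{m/2}$. Hence a ball of radius $r\ge\gamma$ contains at most $(9r/\gamma)^m$ grid points, and they can be listed in time $(r/\gamma+1)^{O(m)}$. Normalizing grid points gives an \emph{angular $\gamma$-net}: a set of $O(1/\gamma)^m$ unit vectors such that every unit vector is within angle $\gamma$ of one of them.

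\paragraph{Covering.}
The next claim is a deterministic form of the covering argument of \cite{FN18}, with additional upper bound constraints. The proof uses pessimistic estimators \cite{Rag88}.

\begin{claim}\label{claim:cover}
Let $\mathcal{C},\mathcal{D}$ be families of subsets of a finite set $\Gamma$, with $H$ members in total, and let $0<G\le F\le1$. Suppose that some distribution $\nu$ on $\Gamma$ has $\nu(E)\ge G$ for all $E\in\mathcal{C}$ and $\nu(E)\le F$ for all $E\in\mathcal{D}$. Then, without knowing $\nu$, one can find in time $\poly(|\Gamma|,H,1/G)$ a list of $T=\lceil\ln(2H)/G\rceil$ elements that meets every $E\in\mathcal{C}$ and has at most $Q=2FT+\log_2(2H)$ entries in every $E\in\mathcal{D}$.
\end{claim}
\begin{proof}
Let $h_t(E)$ count the entries in $E$ among the first $t$, and set
\[
\Phi_t=\sum_{E\in\mathcal{C}:\,h_t(E)=0}(1-G)^{T-t}+\sum_{E\in\mathcal{D}}2^{h_t(E)-Q}(1+F)^{T-t}~.
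\]
Every term of $\Phi_0$ is at most $1/(2H)$. If the next entry is drawn from $\nu$, the expectation of $\Phi_{t+1}$ is at most $\Phi_t$. So always choosing the entry that minimizes $\Phi_{t+1}$ gives $\Phi_T\le1/2$. A violated requirement would contribute at least $1$ to $\Phi_T$.
\end{proof}

\paragraph{Sketches.}
A matrix $A$ \emph{$\delta$-preserves} a set $V$ if $\big|\|Av\|^2-\|v\|^2\big|\le\delta\|v\|^2$ for all $v\in V$. We need the following variant of the derandomized Johnson--Lindenstrauss lemma of \cite{EIO02,Siv02}.

\begin{claim}\label{claim:JL}
Let $V_1,\dots,V_s\subset\R^d$ have at most $N$ vectors each, and let $\delta\in(0,1)$. For $m=O(\delta^{-2}\log(2N))$, one can compute in time $\poly(s,N,d,m)$ a matrix $A\in\{\pm1/\sqrt m\}^{m\times d}$ that $\delta$-preserves at least $3s/4$ of these sets.
\end{claim}
\begin{proof}
We may assume that all vectors are unit vectors. Let $k$ be the least even integer with $2^k\ge4N$. For a matrix with independent random signs, the Hanson--Wright inequality \cite{RV13} gives $\Pr[|\|Av\|^2-1|>t]\le2e^{-\Omega(m\min\{t,t^2\})}$. Thus $\mathbb{E}(\|Av\|^2-1)^k\le(\delta/2)^k$ for a suitable $m=O(k/\delta^2)$. It follows that
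\[
\Psi=\sum_{i}\sum_{v\in V_i}\Big(\frac{\|Av\|^2-1}{\delta}\Big)^k
\]
has expectation at most $s/4$. Fix the signs one at a time without increasing the conditional expectation. This expectation is computable in polynomial time: each coordinate of $Av$ is a sum of independent variables, $\|Av\|^2$ is the sum of the squares of these independent coordinates, and the first $2k$ moments of an independent sum follow from the binomial formula, one summand at a time. At the end $\Psi\le s/4$, and each set that is not preserved contributes more than $1$.
\end{proof}

\begin{claim}\label{claim:frame}
Let $V\subset\R^d$ have $N$ vectors, and let $\delta\in(0,1)$. For $m=O(\delta^{-2}\log(2Nd))$, one can compute in time $\poly(N,d,m)$ matrices $A_1,\dots,A_d\in\R^{m\times d}$, stored in $O(dm)$ words, each of which $\delta$-preserves $V$, such that
\begin{equation}\label{eq:frame}
\frac1d\sum_{j=1}^d\|A_jx\|^2=\|x\|^2\qquad\text{for every }x\in\R^d~.
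\end{equation}
\end{claim}
\begin{proof}
Let $D_j$ be the diagonal matrix whose diagonal is row $j$ of the $d\times d$ Walsh--Hadamard matrix, with entries $\pm1$. Apply Claim~\ref{claim:JL} to the single set $\bigcup_jD_jV$, and put $A_j=AD_j$. Each $D_j$ is an isometry, so $A_j$ $\delta$-preserves $V$. The columns of the Hadamard matrix are orthogonal, so $\frac1d\sum_jD_jA^\top AD_j$ is the diagonal part of $A^\top A$. This is the identity, because the columns of $A$ are unit vectors.
\end{proof}

\section{Deterministic Dimension Reduction}

In this section we prove the main reduction, given as Algorithm~\ref{alg:query}.

Choose sketches $A_j$ that preserve inner products between data points. For a data point $p$, the vector $A_j^\top A_jp-p$ is then nearly orthogonal to all of $P$. Moving the query along such a vector changes all its squared distances to $P$ by nearly the same amount. We query each sketch and test the answers against the true query. If all the answers fail, then they appear closer in the sketches than they really are. This forces the query to have a substantial component along an average of the vectors above. Removing part of that component brings the query closer to its near neighbor, and this can happen only a bounded number of times.

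\begin{theorem}\label{thm:reduction}
Let $P\subset\R^d$ be a set of $n$ points in a ball of radius $R\ge1$, and let $c\ge1$ and $\eps\in(0,1/4]$. In time $\poly(n,c,R,1/\eps)$ one can deterministically compute $O(\frac d\eps\log\frac{cR}\eps)$ sets with the following properties.
\begin{itemize}
\item Each set consists of $n$ points in a ball of radius $2cR/\sqrt\eps$ in $\R^m$, where $m=O(R^4\eps^{-4}\log n)$.
\item Deterministic $c$-ANN structures for these sets yield a deterministic $c(1+3\eps)$-ANN structure for $P$, with $O(d(n+m))$ additional space. A query calls each structure $O(R^2/\eps^2)$ times, and spends $O(dm)$ additional time per call.
\end{itemize}
\end{theorem}

\begin{algorithm}[ht]
\caption{\texttt{Query}$(q)$}\label{alg:query}
\begin{algorithmic}[1]
\STATE Set $x_0=q$, $\bar c=c(1+\eps)$, $h=\eps/(18R^2)$ and $T=\lfloor2/(h\eps)\rfloor+1$.
\FOR{$t=0,\dots,T-1$}
\STATE For each $j\in[d]$, let $p_j\in P$ be the answer of oracle $j$ on $A_jx_t$.
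\STATE If some $p_j$ satisfies $\|q-p_j\|^2\le\bar c^2+4\eps$, return it.\label{line:return}
\STATE Set $g_t=\frac1d\sum_j(A_j^\top A_jp_j-p_j)$ and $x_{t+1}=x_t-hg_t$.
\ENDFOR
\STATE Report that $q$ has no near neighbor.
\end{algorithmic}
\end{algorithm}

\begin{proof}
Translate so that $P\subset B(0,R)$, and let $\zeta=\eps^2/12$. Apply Claim~\ref{claim:frame} to $\{p\pm p':p,p'\in P\}$ with $\delta=\zeta/R^2$. By polarization,
\begin{equation}\label{eq:ip}
|\ip{A_jp}{A_jp'}-\ip{p}{p'}|\le\zeta\qquad\text{for all }j\text{ and all }p,p'\in P~.
\end{equation}
In particular $A_jP\subset B(0,2R)$.

\paragraph{The oracles.}
Let $r_i=(1+\eps)^i\sqrt\eps/c$, for $i=0,1,\dots$ up to the first index with $r_i\ge4R/\eps$. The sets in the theorem are the sets $A_jP/r_i$, so we have a $c$-ANN structure for $A_jP$ with each radius $r_i$. On input $y$, oracle $j$ queries all of them. Among their answers and one fixed point of $P$, it returns the point $p$ that minimizes $\|y-A_jp\|$. We claim that
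\begin{equation}\label{eq:oracle}
\|y-A_jp\|^2\le\bar c^2\cdot\dist(y,A_jP)^2+\eps~.
\end{equation}
If the distance is at most $r_0$, some answer is within $cr_0=\sqrt\eps$. If it lies in $(r_{i-1},r_i]$, some answer is within $cr_i=\bar cr_{i-1}$. If it exceeds $4R/\eps$, every point is a $(1+\eps)$-approximation, since $A_jP$ has diameter at most $4R$.

\paragraph{Drift bound.}
By \eqref{eq:ip}, $|\ip{g_t}{p}|\le\zeta$ for every $p\in P$. Also $\|g_t\|\le3R$. Indeed, for a unit vector $v$, Cauchy--Schwarz and \eqref{eq:frame} give $\frac1d\sum_j\ip{A_jv}{A_jp_j}\le2R$, and the average of the points $p_j$ has norm at most $R$.

Let $p^*\in P$ satisfy $\|q-p^*\|\le1$. Since $Th\le3/\eps$, for every $p\in P$ and $t\le T$ we have $2|\ip{x_t-q}{p-p^*}|\le4Th\zeta\le\eps$. Expanding the squares gives
\begin{equation}\label{eq:drift}
\|x_t-p\|^2-\|x_t-p^*\|^2~\ge~\|q-p\|^2-\|q-p^*\|^2-\eps~.
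\end{equation}

\paragraph{Progress bound.}
Write $\Delta_t=\|x_t-p^*\|^2$, so $\Delta_0\le1$. Suppose that $\Delta_t\le1$ and that round $t$ does not return. By \eqref{eq:drift}, for every $j$,
\[
\|x_t-p_j\|^2~\ge~\Delta_t+\bar c^2-1+3\eps~\ge~\bar c^2\Delta_t+3\eps~.
\]
On the other hand, \eqref{eq:oracle} and \eqref{eq:frame} give
\[
\frac1d\sum_j\|A_j(x_t-p_j)\|^2~\le~\frac{\bar c^2}d\sum_j\|A_j(x_t-p^*)\|^2+\eps~=~\bar c^2\Delta_t+\eps~.
\]
Average the first bound over $j$ and subtract the second. The terms that are quadratic in $x_t$ cancel by \eqref{eq:frame}, leaving
\[
2\eps~\le~2\ip{x_t}{g_t}+\frac1d\sum_j\big(\|p_j\|^2-\|A_jp_j\|^2\big)~\le~2\ip{x_t}{g_t}+\zeta~.
\]
Thus $\ip{x_t-p^*}{g_t}\ge\eps-3\zeta/2\ge\eps/2$, and
\[
\Delta_{t+1}~\le~\Delta_t-h\eps+9h^2R^2~=~\Delta_t-h\eps/2~.
\]
If no round returned, induction would give $\Delta_T\le1-Th\eps/2<0$, which is impossible. So Line~\ref{line:return} returns a point, and its distance from $q$ is at most $\sqrt{\bar c^2+4\eps}\le c(1+3\eps)$.

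\paragraph{Time and space.}
There are $T=O(R^2/\eps^2)$ rounds. Each calls every structure once, and performs $O(1)$ multiplications by some $A_j$ or $A_j^\top$ per call. Besides the given structures, we store only $P$ and the matrices.
\end{proof}

\section{Corollaries and Extensions}

We now combine Theorem~\ref{thm:reduction} with three lemmas. The first, proved in Section~\ref{sec:const}, removes the assumption that $P$ is bounded.

\begin{lemma}\label{lem:local}
For every fixed $\eta\in(0,1]$ there is a constant $R$ with the following property. Given $n$ points $P\subset\R^d$, one can deterministically compute in polynomial time a family of at most $n$ clusters $C\subseteq P$, each contained in a ball of radius $R$, with $\sum_C|C|\le n^{1+\eta}$. Moreover, one can compute a structure of size $O(dn^{1+\eta})$ that maps any $q\in\R^d$, in time $O(d^2\log^2n)$, to a cluster containing $P\cap B(q,1)$.
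\end{lemma}

The other two lemmas handle logarithmic dimension, and are proved in Section~\ref{sec:low}.

\subsection{Approximation \texorpdfstring{$1+\eps$}{1+epsilon}}

\begin{lemma}\label{lem:table}
Let $\eps\in(0,1/4]$ and $R\ge2$. Every $n$-point set in $B(0,R)\subset\R^m$ has a deterministic $(1+7\eps)$-ANN structure with space $n^{O(\eps^{-2}\log(1/\eps))}\poly(m,\log R)$ and query time $\poly(m,\log n,1/\eps,\log R)$. The preprocessing time is polynomial in the space bound and in $(R/\eps)^m$.
\end{lemma}

\begin{corollary}\label{cor:eps}
For every $\eps\in(0,1/2)$, every $n$-point subset of $\ell_2^d$ has a deterministic $(1+\eps)$-ANN structure with space $d\cdot n^{O(\eps^{-2}\log(1/\eps))}$, query time $\poly(d,\log n,1/\eps)$, and preprocessing time $d\cdot n^{O(\eps^{-4}\log(1/\eps))}$.
\end{corollary}
\begin{proof}
Use Lemma~\ref{lem:local} with $\eta=1$, so that $R=O(1)$. Apply Theorem~\ref{thm:reduction} with $c=1+7\eps$ to each cluster. The resulting sets have dimension $O(\eps^{-4}\log n)$ and radius $O(\eps^{-1/2})$, and we use Lemma~\ref{lem:table} for each of them. The approximation is $(1+7\eps)(1+3\eps)$. Running the construction with $\eps/20$ in place of $\eps$ completes the proof.
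\end{proof}

\subsection{Time--Space Tradeoff}

\begin{lemma}\label{lem:tree}
Fix $c>1$, $R,M\ge1$ and $\eta>0$, and let $\rho_u,\rho_q\ge0$ satisfy \eqref{eq:tradeoff} with equality. Every $n$-point set in $B(0,R)\subset\R^m$, with $m\le M\log n$, has a deterministic $(c+\eta)$-ANN structure with space $O(n^{1+\rho_u+\eta})$, query time $O(n^{\rho_q+\eta})$, and polynomial preprocessing time.
\end{lemma}

\begin{corollary}\label{cor:tradeoff}
Fix $c>1$ and $\eta>0$, and let $\rho_u,\rho_q\ge0$ satisfy \eqref{eq:tradeoff}. Every $n$-point subset of $\ell_2^d$ has a deterministic $c$-ANN structure with space $O(dn^{1+\rho_u+\eta})$, query time $O(d^2n^{\rho_q+\eta})$, and polynomial preprocessing time.
\end{corollary}
\begin{proof}
Assume $\eta\le1$. The pair $(\rho_u+\eta/3,\rho_q+\eta/3)$ satisfies \eqref{eq:tradeoff} strictly, so it also satisfies it for some $c_1\in(1,c)$. Decrease the two exponents until equality holds for $c_1$. Choose constants $\eps,\eta'>0$ with $\eta'\le\eta/3$ and $(c_1+\eta')(1+3\eps)\le c$.

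Apply Lemma~\ref{lem:local} with parameter $\eta/3$, and Theorem~\ref{thm:reduction} to each cluster $C$. This gives $O(d)$ sets of constant radius in dimension $O(\log|C|)$. Use Lemma~\ref{lem:tree} with $c_1$ and $\eta'$ for each of them. The total space is $O(dn^{\rho_u+2\eta/3})\sum_C|C|=O(dn^{1+\rho_u+\eta})$. A query locates one cluster and makes $O(d)$ calls, each of cost $O(n^{\rho_q+2\eta/3}+d\log n)$.
\end{proof}

Taking $\rho_u=\rho_q$ gives the exponent $1/(2c^2-1)$. Taking $\rho_u=0$ gives space $O(dn^{1+\eta})$ and query time sublinear in $n$, for every $c>1$ and small enough $\eta$.

\subsection{\texorpdfstring{$\ell_1$}{l1} and Hamming Space}

\begin{corollary}\label{cor:l1}
Up to $\poly(d)$ factors, Corollary~\ref{cor:eps} holds in $\ell_1^d$, and so does Corollary~\ref{cor:tradeoff} with \eqref{eq:tradeoff} replaced by $c\sqrt{\rho_q}+(c-1)\sqrt{\rho_u}\ge\sqrt{2c-1}$. In particular, both hold in the Hamming cube.
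\end{corollary}
\begin{proof}
Since $\|x\|\le\|x\|_1$, the cluster found by Lemma~\ref{lem:local} contains all the $\ell_1$ near neighbors of $q$. After translation, this cluster and every query with a near neighbor in it lie in $[-R-1,R+1]^d$. Round each coordinate down to a multiple of $\eps/d$ and write it in unary. This maps the box into $\{0,1\}^{d'}$, with $d'=O(Rd^2/\eps)$, by a function $f$ satisfying
\[
\Big|\frac\eps d\|f(x)-f(y)\|^2-\|x-y\|_1\Big|\le\eps~.
\]
A Euclidean $c'$-ANN structure for the image, with radius $\sqrt{(1+\eps)d/\eps}$, therefore has approximation $(c')^2(1+\eps)+\eps$ in $\ell_1$. For the first statement take $c'=1+\eps$ and rescale $\eps$. For the second take $c'$ slightly below $\sqrt c$, use continuity as in Corollary~\ref{cor:tradeoff}, and choose $\eps$ and the parameter of Lemma~\ref{lem:local} small enough.
\end{proof}

\section{Sketches Induce Decompositions}\label{sec:const}

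In this section we partition $\R^d$ in $d$ ways and attach a cluster of data points to each cell. Every cluster has small diameter, and every query shares a cell with its near neighbor in at least one partition. As in \cite{FN18}, it then suffices to keep one center per cluster. The cells come from a shifted grid, whose randomized analysis goes back to \cite{AKS14}.

\begin{theorem}\label{thm:const}
For every fixed $\eta\in(0,1]$, every $n$-point subset of $\ell_2^d$ has a deterministic $O(\eta^{-3/2})$-ANN structure with space $O(dn^{1+\eta})$, query time $O(d^2\log^2n)$, and polynomial preprocessing time.
\end{theorem}
\begin{proof}
Apply Claim~\ref{claim:frame} to $\{p-p':p,p'\in P\}$ with $\delta=1/2$, so $m=O(\log n)$. Choose an integer $k=O(1/\eta)$ with $e^{5m/k}\le n^{\eta/2}$, and let $u=\sqrt{k/m}$. For $y\in\R^m$, write $a_i(y)=\lfloor y_i/u\rfloor$.

Fix $j$. For each coordinate $i$ we will choose a shift $\sigma_i\in\{0,\dots,k-1\}$, and split $\mathbb{Z}$ into intervals of $k$ consecutive integers that start at $\sigma_i$ modulo $k$. A \emph{cell} is specified by one interval $I_i$ per coordinate, and consists of all $y$ with $a_i(y)\in I_i$ for every $i$. Let $\gap(a,I)=\max\{\dist(a,I)-1,0\}$. The \emph{cluster} of the cell consists of the points $p\in P$ with
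\[
\sum_{i=1}^m\gap(a_i(A_jp),I_i)^2\le m/k~.
\]
For each nonempty cluster we store an arbitrary member, its center, in a dictionary keyed by the cell. A query $q$ looks up the cell of $A_jq$ for every $j$, and returns the closest center found.

\paragraph{Approximation bound.}
Let $\|q-p^*\|\le1$. By \eqref{eq:frame}, some $j$ has $\|A_j(q-p^*)\|\le1$. For the cell of $A_jq$, the $i$th gap of $p^*$ is at most $|(A_j(q-p^*))_i|/u$. The squared gaps thus sum to at most $1/u^2=m/k$, and $p^*$ belongs to the cluster.

Now let $p$ be any member of this cluster. Coordinate $i$ of $A_j(p-q)$ has absolute value at most $u\cdot(\gap(a_i(A_jp),I_i)+k+1)$. Hence $\|A_j(p-q)\|\le1+(k+1)\sqrt k\le3k^{3/2}$. Since $A_j$ preserves differences of data points, the cluster has diameter at most $\sqrt2\cdot6k^{3/2}\le9k^{3/2}$. Its center is therefore within $10k^{3/2}$ of $q$.

\paragraph{Space bound.}
Let $f(a,\sigma)=\sum_I2^{-\gap(a,I)^2}$, summed over the intervals of shift $\sigma$ with gap at most $m$. A point $p$ belongs to at most $2^{m/k}\prod_if(a_i(A_jp),\sigma_i)$ clusters. The interval containing $a$ contributes $1$ to $f$. As $\sigma$ ranges over its $k$ values, each positive integer occurs once as the distance from $a$ to an interval on its right, and once on its left. So the average of $f(a,\sigma)$ over $\sigma$ is at most $1+\frac2k\sum_{t\ge0}2^{-t^2}\le1+4/k$.

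Choose $\sigma_1,\dots,\sigma_m$ in order, with $\sigma_t$ minimizing $\sum_p\prod_{i\le t}f(a_i(A_jp),\sigma_i)$. The clusters then have total size at most $n2^{m/k}(1+4/k)^m\le n^{1+\eta/2}$. The cells whose clusters contain $p$ can be listed coordinate by coordinate in polynomial time, since every partial choice within the budget $m/k$ can be completed with zero gaps. Each key takes $m$ words. The bounds follow on summing over $j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Build the structure of Theorem~\ref{thm:const}, and let $c_0$ be its approximation. Put $\Delta=c_0+1$ and $k=\lceil1/\eta\rceil$. We use ball growing, as in \cite{AP90}, with all balls taken inside $P$. Every $p\in P$ has a radius $r(p)\in\{\Delta,3\Delta,\dots,3^{k-1}\Delta\}$ with $|B(p,3r(p))|\le n^{1/k}|B(p,r(p))|$, since otherwise $|B(p,3^k\Delta)|>n$.

Scan the points by nonincreasing $r(p)$, and select $p$ if $B(p,r(p))$ is disjoint from the balls of the points selected earlier. The clusters are the sets $B(p,3r(p))$ for selected $p$. They have radius at most $R=3^k\Delta$, and by disjointness their total size is at most $n^{1+1/k}$. Every $p\in P$ is within $2r(p')$ of a selected point $p'$, so the cluster of $p'$ contains $B(p,\Delta)$. We store a pointer from $p$ to this cluster.

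If $q$ has a near neighbor, Theorem~\ref{thm:const} finds a point $p$ with $\|q-p\|\le c_0$. All near neighbors of $q$ lie in $B(p,\Delta)$, so we return the cluster that $p$ points to. Otherwise any cluster will do.
\end{proof}

\section{Decompositions in Logarithmic Dimension}\label{sec:low}

In low dimension we can afford to treat each point of a net of the queries as a separate constraint. Throughout this section, $S\subset B(0,R)\subset\R^m$ is the data set, and $p^*\in S$ denotes a point with $\|q-p^*\|\le1$.

\subsection{Lookup Tables}

We derandomize the tables of \cite{IM98}.

\begin{proof}[Proof of Lemma~\ref{lem:table}]
Let $\mathcal{N}$ be the set of $\eps$-grid points in $B(0,R+2)$. A matrix \emph{serves} $y\in\mathcal{N}$ if it $\eps$-preserves $\{y-p:p\in S\}$. Apply Claim~\ref{claim:JL} repeatedly to the points that are not yet served. After $O(\log|\mathcal{N}|)=O(m\log(R/\eps))$ applications every point is served, and each matrix has $m'=O(\eps^{-2}\log n)$ rows.

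For each matrix $A$ we build a dictionary. Its keys are the $\eps$-grid points $z\in\R^{m'}$ within distance $1+3\eps$ of $AS$, and its value at $z$ is some $p\in S$ with $\|z-Ap\|\le1+3\eps$. There are at most $n(18/\eps)^{m'}$ keys. A query rounds $q$ to a grid point $y$. Then, for each $A$, it rounds $Ay$ to a grid point $z$ and looks $z$ up. It returns the closest point found.

If $p^*$ exists then $y\in\mathcal{N}$. For a matrix $A$ that serves $y$, we have $\|z-Ap^*\|\le\eps+(1+\eps)^{3/2}\le1+3\eps$, so $z$ is a key. Its value $p$ satisfies $\|q-p\|\le\eps+(1+4\eps)/\sqrt{1-\eps}\le1+7\eps$.
\end{proof}

\subsection{Filters}

Fix $c,\rho_u,\rho_q$ as in Lemma~\ref{lem:tree}, and define $\theta\in(0,\pi/2)$ by $\cos\theta=1-1/c^2$. Equality in \eqref{eq:tradeoff} reads $\sqrt{\rho_q}+\cos\theta\sqrt{\rho_u}=\sin\theta$. Hence $\sqrt{\rho_u}=\tan\psi$ for some $\psi\in[0,\theta]$. With $a=\cos\psi$ and $b=\cos(\theta-\psi)$, we get
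\begin{equation}\label{eq:rho}
1+\rho_u=\frac1{a^2}~,\qquad\rho_q=\frac{1-b^2}{a^2}~.
\end{equation}
Fix a constant $0<\xi\le\cos^2\theta/20$. For a parameter $L$, set
\[
\tau=e^{-a^2L^2/2}~,\qquad\lambda=\tau e^{5\xi L^2}~.
\]
Let $Z$ be a set of unit vectors. A \emph{filter} is a vector $g\in\R^m$, and its \emph{bucket} is $Z(g)=\{z\in Z:\ip gz\ge(a-\xi)L\}$. A unit vector $y$ \emph{passes} $g$ if $\ip gy\ge(b-3\xi)L$.

\begin{lemma}\label{lem:filter}
Fix $M'\ge1$, and let $L$ be sufficiently large. Suppose that $2\le m\le M'L^2$ and $|Z|\le N\le e^{M'L^2}$, and that for every unit vector $w$ at most $\tau N$ points $z\in Z$ have $\ip zw>\xi$. Then one can deterministically compute, in time $e^{O(L^2)}$, a list of at most $T_0=e^{(1+2\xi)L^2/2}$ filters such that:
\begin{enumerate}
\item Every bucket has at most $\lambda N$ points.
\item Every unit vector passes at most $Q_0=e^{(1-b^2+12\xi)L^2/2}$ filters of the list.
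\item If a unit vector $y$ is within angle $\theta$ of $z\in Z$, then $y$ passes a filter of the list whose bucket contains $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Lambda=2\sqrt{M'}+2$. Let $\Gamma$ consist of the points $g$ of the $(\xi L/2)$-grid with $\|g\|\le\Lambda L$ and $|Z(g)|\le\lambda N$. Note that $0\in\Gamma$. Let $\mathcal{U}$ be an angular $(\xi/\Lambda)$-net. Both sets have size $e^{O(L^2)}$. We will apply Claim~\ref{claim:cover} to the families
\begin{align*}
\mathcal{C}:&\quad E_{z,u}=\{g\in\Gamma:z\in Z(g),~\ip gu\ge(b-2\xi)L\}&&\text{for }z\in Z,~u\in\mathcal{U}\text{ at angle at most }\theta+\xi/\Lambda,\\
\mathcal{D}:&\quad E_u=\{g\in\Gamma:\ip gu\ge(b-4\xi)L\}&&\text{for }u\in\mathcal{U}.
\end{align*}
To define $\nu$, draw a standard Gaussian vector $\tilde g$ and round it to a grid point $g$. Output $g$ if $g\in\Gamma$, and $0$ otherwise. By the Gaussian tail bound,
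\[
\nu(E_u)~\le~\Pr[\ip{\tilde g}u\ge(b-5\xi)L]~\le~e^{-(b^2-10\xi)L^2/2}~=:~F~.
\]

Next fix a pair $z,u$ from $\mathcal{C}$. On the arc between them there is a unit vector $w$ within angle $\psi$ of $z$ and within angle $\theta-\psi+\xi$ of $u$. So $\ip wz\ge a$ and $\ip wu\ge b-\xi$. Complete $w$ to an orthonormal basis $w,w'$ of a plane containing $z$ and $u$, and let $g_\perp$ be the component of $\tilde g$ orthogonal to this plane. Consider the event
\[
\mathcal{E}:\qquad L\le\ip{\tilde g}w\le L+1\quad\text{and}\quad|\ip{\tilde g}{w'}|\le1~.
\]
It is independent of $g_\perp$. For large $L$ its probability is at least $2G$, where $G=e^{-(1+\xi)L^2/2}$. On $\mathcal{E}$ we have
\[
\ip gz\ge aL-1-\xi L/2\ge(a-\xi)L~,\qquad\ip gu\ge(b-\xi)L-1-\xi L/2\ge(b-2\xi)L~.
\]
It remains to see that $g\in\Gamma$ with good probability. On $\mathcal{E}$, every $z'\in Z$ with $\ip{z'}w\le\xi$ satisfies
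\[
\ip g{z'}~\le~\xi L/2+\xi(L+1)+1+\ip{g_\perp}{z'}~\le~3\xi L+\ip{g_\perp}{z'}~.
\]
Such a point lies in $Z(g)$ with conditional probability at most $e^{-(a-4\xi)^2L^2/2}\le\tau e^{4\xi L^2}$. There are at most $\tau N$ other points, so $\mathbb{E}[\,|Z(g)|\mid\mathcal{E}]\le2\tau e^{4\xi L^2}N\le\lambda N/4$. Also $\mathbb{E}\|g_\perp\|^2\le m$. By Markov's inequality, with conditional probability at least $1/2$ we have both $|Z(g)|\le\lambda N$ and $\|g_\perp\|\le2\sqrt m$. The latter gives $\|g\|\le\Lambda L$. Hence $\nu(E_{z,u})\ge G$.

The number of constraints is $e^{O(L^2)}$. Claim~\ref{claim:cover} therefore returns $O(L^2/G)\le T_0$ filters, with $O(L^2F/G)\le Q_0$ of them in each $E_u$. Property~1 holds by the definition of $\Gamma$. Given a unit vector $y$, take $u\in\mathcal{U}$ within angle $\xi/\Lambda$ of it. Then $|\ip g{y-u}|\le\xi L$ for all $g\in\Gamma$. So every filter that $y$ passes lies in $E_u$, and $y$ passes every filter in $E_{z,u}$. Properties~2 and~3 follow.
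\end{proof}

\subsection{The Search Tree}\label{sec:tree}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
Set $\gamma=\xi^2/4$, $J=\lceil R^2/\gamma^2\rceil$ and $K=\lceil J/\xi\rceil$. Choose $L$ so that $\lambda=n^{-1/K}$, that is,
\[
\frac{L^2}2=\frac{\ln n}{K(a^2-10\xi)}~.
\]
Then $m$ and $\ln n$ are both $O(L^2)$, as Lemma~\ref{lem:filter} requires, and we may assume $m\ge2$. Let $N_k=\lambda^kn$, and let $\mathcal{W}$ be an angular $(\gamma/R)$-net. It has polynomial size.

\paragraph{Construction.}
A node is a tuple $(C,o,r,k)$, where $C\subseteq S\cap B(o,r)$ is nonempty and $|C|\le N_k$. The root is $(S,0,R,0)$. If $k=K$ or $r\le\xi$, the node is a leaf and stores one point of $C$. Otherwise let $r'=\sqrt{r^2-\gamma^2}\ge\xi/2$. For $u\in\mathcal{W}$, the \emph{cap} of $u$ is $\{p\in C:\ip{p-o}u\ge\gamma\}$. It is contained in $B(o+\gamma u,r')$. We create the following children, omitting empty ones.

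First remove the points of $B(o,r')$, and give them to a \emph{ball child} with parameters $(o,r',k)$. Then, as long as some cap contains more than $\tau N_k$ remaining points, remove them and give them to a ball child with parameters $(o+\gamma u,r',k)$. There are at most $1+1/\tau$ ball children. Let $C'$ be the set of remaining points.

If $|C'|\le2\tau N_k$, create a single \emph{bucket child} $(C',o,r,k+1)$. This is valid since $2\tau\le\lambda$. Otherwise do the following two steps.
\begin{itemize}
\item Store a set $Y\subseteq C'$ that has a point outside each cap. Every cap contains less than half of $C'$, so some point of $C'$ avoids at least half of any given collection of caps. A greedy choice thus gives $|Y|=O(\log|\mathcal{W}|)=O(\log n)$.
\item Apply Lemma~\ref{lem:filter} with $N=N_k$ to the directions $z=(p-o)/\|p-o\|$, for $p\in C'$. Store the filters, and give the points of each bucket to a bucket child with parameters $(o,r,k+1)$.
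\end{itemize}
We check the hypothesis of Lemma~\ref{lem:filter}. If $\ip zw>\xi$, then $\ip{p-o}w>\xi r'\ge2\gamma$. So $p$ lies in the cap of a vector $u\in\mathcal{W}$ within angle $\gamma/R$ of $w$, and this cap has at most $\tau N_k$ points of $C'$.

A query starts at the root. At each node it examines the stored points and visits all ball children. It also visits the single bucket child, or the children of those filters that $y=(q-o)/\|q-o\|$ passes (none if $q=o$). It returns the closest point examined.

\paragraph{Approximation bound.}
We show by induction from the leaves that a visit to a node with $p^*\in C$ examines a point within $c+2\xi$ of $q$. At a leaf, either $|C|=1$ or the stored point is within $1+2\xi$ of $q$. If $p^*$ belongs to a ball child or to a single bucket child, we apply induction. Otherwise $p^*\in C'$ and the node has filters. Write $X=\|p^*-o\|$ and $D=\|q-o\|$.

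Suppose first that $X^2+D^2\ge c^2$. Then $D>0$, and the angle between $p^*-o$ and $q-o$ has cosine at least
\[
\frac{X^2+D^2-1}{2XD}~\ge~\frac{X^2+D^2-1}{X^2+D^2}~\ge~1-\frac1{c^2}~=~\cos\theta~.
\]
By Property~3, the query visits a bucket child containing $p^*$, and we apply induction.

Suppose now that $X^2+D^2<c^2$. Take $u\in\mathcal{W}$ within angle $\gamma/R$ of $-y$ (any $u$ if $q=o$), and take $p\in Y$ outside its cap. Then $\ip{p-o}{q-o}\ge-2\gamma D$. Since $X>r'$, we also have $\|p-o\|^2\le r^2\le X^2+\gamma^2$. Therefore
\[
\|p-q\|^2~\le~X^2+\gamma^2+D^2+4\gamma D~\le~(c+2\gamma)^2~.
\]

\paragraph{Time and space.}
A path from the root enters at most $J$ ball children, since each lowers $r^2$ by $\gamma^2$, and at most $K$ bucket children. Hence the tree has at most $2^{J+K+1}(1+1/\tau)^JT_0^K$ nodes. By Property~2, any query visits at most $2^{J+K+1}(1+1/\tau)^JQ_0^K$ of them. By \eqref{eq:rho} and the choice of $L$,
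\[
T_0^K=n^{\frac{1+2\xi}{a^2-10\xi}}=n^{1+\rho_u+O(\xi)}~,\qquad Q_0^K=n^{\frac{1-b^2+12\xi}{a^2-10\xi}}=n^{\rho_q+O(\xi)}~,
\]
where the constants in $O(\xi)$ depend only on $c$. Moreover $1/\tau\le n^{2/K}$, so $(1+1/\tau)^J=O(n^{2\xi})$.

The sets $C$ need not be stored. A node therefore takes $O(m(T_0+1/\tau+\log n))=O(n^{O(\xi)})$ space, and the same time per visit. It is built in polynomial time. Choosing $\xi$ small enough in terms of $c$ and $\eta$ completes the proof.
\end{proof}

\end{document}
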